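\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{S^{n-1}}
\newcommand{\Ch}{\mathcal C}
\newcommand{\one}{\mathbf 1}
\newcommand{\dv}{\operatorname{div}}

\title[Maz'ya's isoperimetric problem in three dimensions]{Maz'ya's fractional isoperimetric problem\\ in three dimensions and visible star sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Maz'ya asked whether balls maximize the fractional perimeter $P_s$ among sets of prescribed perimeter. The planar case was recently settled by Frank and Ivanisvili. We answer the question affirmatively in $\R^3$, for every $0<s<1$ and all sets of finite perimeter. An explicit remainder shows that balls are the only maximizers and gives quadratic stability. As a consequence, we find the best constant and all extremals of the critical embeddings of $BV(\R^3)$ into fractional Sobolev spaces. The proof solves a concave extremal problem for the radial functions of the star sets visible from the boundary, under a constraint obtained from the Gauss map. It also covers a class of nonhomogeneous kernels. In every dimension, we answer Maz'ya's question for small $s$, and we prove that balls are the global optimizers of the ratio of two fractional perimeters in an explicit range of orders.
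\end{abstract}
\maketitle

\section{Introduction}

The isoperimetric inequality bounds the volume of a set $E\subset\R^n$ by its perimeter $P(E)$. Through the coarea formula, it is equivalent to the sharp Sobolev inequality for functions of bounded variation; see Maz'ya \cite{MazyaBook}. Between volume and perimeter lie the fractional perimeters
\[
P_s(E)=\int_E\int_{\R^n\setminus E}\frac{dx\,dy}{|x-y|^{n+s}},\qquad 0<s<1,
\]
studied by Visintin \cite{Visintin} and by Caffarelli, Roquejoffre, and Savin \cite{CRS}. After normalization, they tend to the volume as $s\to0$ \cite{MS} and to the perimeter as $s\to1$ \cite{BBM,Davila}. One may therefore ask whether the isoperimetric inequality splits into two sharp inequalities,
\begin{equation}\label{eq:chain}
\left(\frac{|E|}{|B|}\right)^{1/n}\leq
\left(\frac{P_s(E)}{P_s(B)}\right)^{1/(n-s)}\leq
\left(\frac{P(E)}{P(B)}\right)^{1/(n-1)},
\end{equation}
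where $B$ is the unit ball.

The first inequality in \eqref{eq:chain} follows from rearrangement, as shown by Almgren and Lieb \cite{AL}. Frank and Seiringer \cite{FS} proved that only balls give equality. Ludwig \cite{Ludwig} introduced its anisotropic form, and Haddad and Ludwig \cite{HL} found a stronger affine inequality.

The second inequality was posed as an open problem by Maz'ya \cite{MazyaProblems}. Symmetrization does not decide it, because it lowers both sides. Di Castro, Novaga, Ruffini, and Valdinoci \cite{DNRV} considered the corresponding ratio of two fractional perimeters. They proved that optimizers exist and are regular, and that the deficit of higher order controls the deficit of lower order. Alberti, Cozzi, Massaccesi, and Mirmina \cite{ACMM} showed that the ball is a local optimizer of that ratio among nearly spherical sets. In September 2026, Frank and Ivanisvili \cite{FI} obtained the sharp comparison of $P_s$ with $P$ in the plane. We know of no earlier proof of the second inequality in \eqref{eq:chain} for any $n\geq3$.

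A related extremal problem appears in the work of Li and Huang \cite{LH} on affine fractional Orlicz--Sobolev inequalities. To optimize a nonlocal energy over star bodies, they take a power of the radial function as the unknown. The energy becomes an integral of strictly convex functions of this density, and the volume constraint becomes linear. The Euler equation can then be solved in each direction, and a supporting line shows that its solution is the global optimizer. No homogeneity is needed.

Here we solve Maz'ya's problem in $\R^3$ through an extremal problem of similar form. To each boundary point we attach the star set of points of $E$ visible from it. The fractional perimeter is bounded by a concave functional of the radial densities of these sets. No constraint is given in advance, so we read the Euler equation backwards and choose the linear constraint for which the ball is the optimizer. The main step is to prove that every set of the same perimeter satisfies that constraint. This follows by comparing its weight with a kernel of negative type in the two normals at the ends of a chord.

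The integral geometry is that of Croke's four-dimensional isoperimetric inequality \cite{Croke}, which Kloeckner and Kuperberg \cite{KK} recast as a linear program for the distribution of chords. Croke bounds the measure of the pairs of mutually visible boundary points by $P(E)^2$. The new element here is to weight these pairs by a function of the distance between their normals. The facts about kernels of negative type that we need go back to Schoenberg \cite{Schoenberg} and Bj\"orck \cite{Bjorck}.

We assume that $n\geq2$ and that all sets $E$ are measurable with $0<|E|<\infty$. Sets are identified up to null sets. We write $B_R$ for the centered ball of radius $R$ and put $\omega_n=|B|$. Integrals over $\Sph$ and $\partial E$ are taken with respect to surface measure. For $E\subset\R^3$ of finite perimeter, the volume radius $r$ and the area radius $R$ are defined by
\begin{equation}\label{eq:radii}
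|E|=\tfrac43\pi r^3,\qquad P(E)=4\pi R^2.
\end{equation}
By the isoperimetric theorem, $r\leq R$, with equality only for balls.

\begin{theorem}[Maz'ya's inequality in three dimensions]\label{thm:main}
Let $0<s<1$ and put
\[
C_s=\frac{2\pi^{(1+s)/2}}{s(1-s)(3-s)}.
\]
Every set $E\subset\R^3$ of finite perimeter satisfies
\begin{equation}\label{eq:main}
P_s(E)\leq C_s\,P(E)^{(3-s)/2}
\left[1-\frac{(1-s)^2(3-s)}{16}\left(1-\frac{r^4}{R^4}\right)\right].
\end{equation}
In particular, $P_s(E)\leq C_sP(E)^{(3-s)/2}$, with equality if and only if $E$ is a ball.
\end{theorem}

No convexity, connectedness, or regularity is assumed. The functional form of the theorem is a sharp Sobolev inequality in which the target norm is itself fractional.

\begin{theorem}[Sharp embedding of $BV$]\label{thm:sobolev}
Let $1<q<3/2$ and $s=3-2q$. Suppose that $f\in L^1_{\rm loc}(\R^3)$ is real valued, that $Df$ is a finite measure, and that $|\{|f|>\tau\}|<\infty$ for all $\tau>0$. Then
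\begin{equation}\label{eq:sobolev}
\left(\iint_{\R^3\times\R^3}\frac{|f(x)-f(y)|^q}{|x-y|^{3+s}}\,dx\,dy\right)^{1/q}
\leq(2C_s)^{1/q}\,|Df|(\R^3).
\end{equation}
Equality holds exactly for the constant multiples of indicator functions of balls.
\end{theorem}

As in \cite{LH}, the argument is not restricted to powers. For measurable $k:(0,\infty)\to[0,\infty)$, define
\begin{equation}\label{eq:Pk}
P_k(E)=\int_E\int_{\R^n\setminus E}k(|x-y|)\,dx\,dy,\qquad
\Phi_k(\ell)=\int_0^\infty\min\{\tau,\ell\}\,k(\tau)\tau^{n-1}\,d\tau.
\end{equation}
For $n=3$ our kernel condition is that, for some nonzero positive measure $m$ on $(0,\infty)$,
\begin{equation}\label{eq:kernel}
\ell\int_\ell^\infty k(\tau)\tau^2\,d\tau=\psi(\ell^2)\quad(\ell>0),
\qquad\text{where}\quad
\psi(\alpha)=\int_0^\infty(1-e^{-\lambda\alpha})\,dm(\lambda).
\end{equation}

\begin{theorem}[General kernels]\label{thm:kernel}
Let $n=3$. Suppose that $\Phi_k(1)<\infty$ and that \eqref{eq:kernel} holds. Then every set $E$ of finite perimeter satisfies
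\begin{equation}\label{eq:general}
P_k(E)\leq P_k(B_R)-4\pi^2\psi'(4R^2)\,(R^4-r^4).
\end{equation}
Hence balls are the only maximizers of $P_k$ among sets of prescribed perimeter.
\end{theorem}

Our remaining results hold in all dimensions. The first concerns the ratio studied in \cite{DNRV,ACMM}. Put
\[
\theta_n(s)=\frac{\Gamma(\frac{1-s}2)}{s\,\Gamma(\frac{n-s}2)}.
\]

\begin{theorem}[Two fractional perimeters]\label{thm:two}
Let $0<s<t<1$ satisfy $\theta_n(t)\leq\theta_n(s)$. If $E\subset\R^n$ and $P_t(E)<\infty$, then
\begin{equation}\label{eq:two}
\left(\frac{P_s(E)}{P_s(B)}\right)^{1/(n-s)}\leq
\left(\frac{P_t(E)}{P_t(B)}\right)^{1/(n-t)},
\end{equation}
with equality if and only if $E$ is a ball.
\end{theorem}

For fixed $n$ and $t$, the hypothesis holds for all small $s$. Since $\theta_3(s)=2/(s(1-s))$, in $\R^3$ it reads $s+t\leq1$.

\begin{theorem}[Small orders]\label{thm:small}
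For every $n\geq2$ there is $s_n>0$ such that the second inequality in \eqref{eq:chain} holds for $0<s\leq s_n$ and all sets $E\subset\R^n$ of finite perimeter. Equality holds if and only if $E$ is a ball.
\end{theorem}

We do not settle Maz'ya's problem for $n\geq4$ and $s>s_n$, nor the comparison \eqref{eq:two} outside the stated range. Remark~\ref{rem:dimension} shows where the main argument uses the dimension.

Section~\ref{sec:prelim} expresses nonlocal perimeters through radial functions. Section~\ref{sec:extremal} solves the extremal problem for the radial density, and Section~\ref{sec:gauss} verifies its constraint. The three-dimensional theorems are deduced in Section~\ref{sec:proof}, which also contains nonpower examples. Sections~\ref{sec:two} and~\ref{sec:small} prove Theorems~\ref{thm:two} and~\ref{thm:small}.

\section{Preliminaries and radial representation}\label{sec:prelim}

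A bounded open set is called \emph{polyhedral} if it is the interior of its closure and its boundary lies in finitely many hyperplanes. For every set $E$ of finite measure and finite perimeter, there are polyhedral sets $E_j$ with $|E_j\triangle E|\to0$ and $P(E_j)\to P(E)$; see \cite[Chapter~13]{Maggi}. Passing to subsequences that converge almost everywhere, Fatou's lemma gives
\begin{equation}\label{eq:lsc}
P_k(E)\leq\liminf_{j\to\infty}P_k(E_j).
\end{equation}
So an upper bound for $P_k(E)$ that is continuous in $|E|$ and $P(E)$ need only be proved for polyhedral sets.

We also use the Riesz rearrangement inequality \cite[Theorem~3.7]{LL} in the following form. If $k\geq0$ is nonincreasing and $E^\star$ is the centered ball of volume $|E|$, then
\begin{equation}\label{eq:riesz}
\int_E\int_Ek(|x-y|)\,dx\,dy\leq\int_{E^\star}\int_{E^\star}k(|x-y|)\,dx\,dy.
\end{equation}

Let $E$ be a polyhedral set or an open ball, with outer unit normal $\nu$. Define
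\[
\Ch=\{(x,u)\in\partial E\times\Sph:\ \nu(x)\cdot u<0\},\qquad
a=-\nu(x)\cdot u,\qquad d\mu=a\,du\,dx.
\]
The part of $E$ visible from $x$ is star shaped about $x$. Its radial function is
\[
\rho(x,u)=\sup\{\ell>0:\ x+\tau u\in E\ \text{for all }0<\tau<\ell\}.
\]
For the other end of the chord we write
\[
y=x+\rho(x,u)u,\qquad b=\nu(y)\cdot u.
\]
Then $0<a,b\leq1$ for $\mu$-almost every $(x,u)$. For $E=B_R$ we have $b=a$ and $\rho=2Ra$.

The next lemma collects standard formulas; compare \cite{Croke,KK,Ludwig}.

\begin{lemma}\label{lem:chords}
Let $E$ be a polyhedral set or a ball, and let $h$, $F$, and $k$ be nonnegative Borel functions. Then
\begin{gather}
\int_\Ch h(a)\,d\mu=\int_\Ch h(b)\,d\mu
=(n-1)\omega_{n-1}P(E)\int_0^1h(\tau)\,\tau(1-\tau^2)^{(n-3)/2}\,d\tau,\label{eq:angles}\\
\int_\Ch F(x,y)\,\frac{\rho^{n-1}}{ab}\,d\mu\leq\int_{\partial E}\int_{\partial E}F(x,y)\,dy\,dx,\label{eq:pairs}\\
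P_k(E)\leq\int_\Ch\Phi_k(\rho)\,d\mu,\label{eq:radial}\\
\int_\Ch\rho^2\,d\mu\leq2\int_E\int_E|z-z'|^{1-n}\,dz\,dz'.\label{eq:second}
\end{gather}
For a ball, all three inequalities are equalities.
\end{lemma}

\begin{proof}
Fix a direction $u$, parallel to no facet if $E$ is polyhedral. Almost every line in direction $u$ meets $E$ in finitely many open intervals and crosses $\partial E$ transversally at their ends. The initial points of these intervals are exactly the boundary points of the line at which $\nu\cdot u<0$. Projection from $\partial E$ to $u^\perp$ has Jacobian $a$ at such points. Therefore, for $G\geq0$ on $\Ch$,
\begin{equation}\label{eq:lines}
\int_\Ch G\,d\mu=\int_{\Sph}\int_{u^\perp}\sum_IG(x_I,u)\,dw\,du,
\end{equation}
where $I$ runs over the components of $E\cap(w+\R u)$ and $x_I$ is the initial point of $I$. The length of $I$ is $\rho(x_I,u)$.

Replacing $u$ by $-u$ in \eqref{eq:lines} exchanges $a$ and $b$. This gives the first equality in \eqref{eq:angles}. The second follows by integrating in $u$ for fixed $x$.

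For fixed $x$, the map $u\mapsto y$ is injective. Its inverse is the radial projection from $x$, which has Jacobian $b/\rho^{n-1}$. Hence
\[
\int_{\{a>0\}}F(x,y)\,\frac{\rho^{n-1}}{b}\,du\leq\int_{\partial E}F(x,y)\,dy.
\]
Integration in $x$ gives \eqref{eq:pairs}.

In polar coordinates,
\begin{align*}
P_k(E)&=\int_{\Sph}\int_0^\infty k(\tau)\tau^{n-1}\,|\{z\in E:z+\tau u\notin E\}|\,d\tau\,du,\\
\int_E\int_E|z-z'|^{1-n}\,dz\,dz'&=\int_{\Sph}\int_0^\infty|\{z\in E:z+\tau u\in E\}|\,d\tau\,du.
\end{align*}
In a component $I$ of length $\rho$, the points $z$ with $z+\tau u\notin E$ have total length at most $\min\{\tau,\rho\}$. Those with $z+\tau u\in E$ have total length at least $(\rho-\tau)_+$. Now \eqref{eq:lines} yields \eqref{eq:radial} and \eqref{eq:second}.

In a ball, each line has at most one component and all boundary points are mutually visible. Thus nothing is lost in these estimates.
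\end{proof}

For $k(\tau)=\tau^{-n-s}$ we have $\Phi_k(\ell)=\ell^{1-s}/(s(1-s))$. Evaluating the beta integral in \eqref{eq:angles} gives
\begin{equation}\label{eq:ball}
2^s(n-s)P_s(B)=c_n\,\theta_n(s),\qquad
c_n=n(n-1)\,\omega_n\omega_{n-1}\Gamma\bigl(\tfrac{n-1}2\bigr).
\end{equation}
When $n=3$, this becomes
\begin{equation}\label{eq:ball3}
P_s(B_R)=\frac{2^{4-s}\pi^2R^{3-s}}{s(1-s)(3-s)}=C_s\,(4\pi R^2)^{(3-s)/2}.
\end{equation}

\section{The extremal problem for the radial density}\label{sec:extremal}

In this section and the next, $n=3$, the kernel satisfies the hypotheses of Theorem~\ref{thm:kernel}, and $E$ is polyhedral with $P(E)=4\pi$. Formula \eqref{eq:angles} then takes the form
\begin{equation}\label{eq:angles3}
\int_\Ch h(4a^2)\,d\mu=\int_\Ch h(4b^2)\,d\mu=\pi^2\int_0^4h(\alpha)\,d\alpha
\end{equation}
for every continuous $h$ on $[0,4]$.

Since \eqref{eq:pairs} is linear in $\rho^2$, we take $\alpha=\rho^2$ as the radial density. By Tonelli's theorem and \eqref{eq:kernel},
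\[
\Phi_k(\ell)=\int_0^\ell\int_\sigma^\infty k(\tau)\tau^2\,d\tau\,d\sigma
=\frac12\int_0^{\ell^2}\frac{\psi(\beta)}{\beta}\,d\beta.
\]
The function $\psi$ is continuous and concave on $[0,\infty)$, with $\psi(0)=0$. It is smooth on $(0,\infty)$, and $\psi'>0$ there. To obtain the remainder in \eqref{eq:general}, we subtract the largest linear function that leaves $\psi$ nondecreasing on $[0,4]$. Thus we set
\begin{equation}\label{eq:gH}
c=\psi'(4),\qquad g(\alpha)=\psi(\alpha)-c\alpha,\qquad
H(\alpha)=\frac12\int_0^\alpha\frac{g(\beta)}\beta\,d\beta=\Phi_k(\sqrt\alpha)-\frac c2\,\alpha,
\end{equation}
and
\[
\Psi(\alpha)=H(\alpha)-\alpha H'(\alpha)=H(\alpha)-\tfrac12g(\alpha).
\]
The functions $g$, $H$, and $\Psi$ are continuous on $[0,\infty)$.

\begin{lemma}\label{lem:convexity}
The function $g$ is nonnegative and nondecreasing on $[0,4]$, and $H$ is concave on $[0,\infty)$. For all $\alpha_1,\alpha_2>0$,
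\begin{equation}\label{eq:geometric}
\Psi(\sqrt{\alpha_1\alpha_2})\leq\tfrac12\Psi(\alpha_1)+\tfrac12\Psi(\alpha_2).
\end{equation}
\end{lemma}

\begin{proof}
The function $g$ is concave on $[0,\infty)$, with $g(0)=0$ and $g'(4)=0$. This proves the first assertion. It also shows that $H'(\alpha)=g(\alpha)/(2\alpha)$ is nonincreasing on $(0,\infty)$. Finally,
\[
\alpha\Psi'(\alpha)=\tfrac12\bigl(g(\alpha)-\alpha g'(\alpha)\bigr),\qquad
\bigl(\alpha\Psi'(\alpha)\bigr)'=-\tfrac12\alpha g''(\alpha)\geq0.
\]
Hence $\xi\mapsto\Psi(e^\xi)$ is convex, which gives \eqref{eq:geometric}.
\end{proof}

Consider the problem of maximizing $\int H(\alpha)\,d\mu$ under an upper bound for $\int W\alpha\,d\mu$. With the multiplier absorbed in the weight, its Euler equation is $H'(\alpha)=W$. On the unit ball the radial density is $4ab$. We therefore choose
\begin{equation}\label{eq:weight}
W=H'(4ab)=\frac{g(4ab)}{8ab}\geq0.
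\end{equation}

\begin{proposition}[The constrained maximum]\label{prop:extremal}
Let $\alpha:\Ch\to[0,\infty)$ be bounded and measurable, and suppose that
\begin{equation}\label{eq:constraint}
\int_\Ch W\alpha\,d\mu\leq\frac{\pi^2}2\int_0^4g(\beta)\,d\beta.
\end{equation}
Then
\[
\int_\Ch H(\alpha)\,d\mu\leq\pi^2\int_0^4H(\beta)\,d\beta.
\]
\end{proposition}

\begin{proof}
The concave function $H$ lies below its tangent at $4ab$. Combining this with \eqref{eq:geometric}, we have almost everywhere on $\Ch$
\[
H(\alpha)\leq H(4ab)+W(\alpha-4ab)=\Psi(4ab)+W\alpha
\leq\tfrac12\Psi(4a^2)+\tfrac12\Psi(4b^2)+W\alpha.
\]
All terms are integrable, since $\mu$ is finite and \eqref{eq:constraint} holds. By \eqref{eq:angles3} and \eqref{eq:constraint}, the integral of the right-hand side is at most
\[
\pi^2\int_0^4\bigl(\Psi+\tfrac12g\bigr)\,d\beta=\pi^2\int_0^4H\,d\beta.\qedhere
\]
\end{proof}

\section{The Gauss map and the constraint}\label{sec:gauss}

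We now show that the density $\rho^2$ of the visible star sets satisfies \eqref{eq:constraint}. We begin with an energy inequality on the sphere, of the kind found in \cite{Schoenberg,Bjorck}.

\begin{lemma}\label{lem:energy}
Let $\sigma$ be a positive measure on $S^2$ of total mass $4\pi$ with $\int v\,d\sigma(v)=0$. Then
\[
\iint g(|v-w|^2)\,d\sigma(v)\,d\sigma(w)\leq4\pi^2\int_0^4g(\beta)\,d\beta.
\]
\end{lemma}

\begin{proof}
Let $\sigma_0$ be surface measure on $S^2$ and put $\eta=\sigma-\sigma_0$. For $\lambda>0$, let
\[
G_\lambda(v,w)=e^{-\lambda|v-w|^2}=e^{-2\lambda}\sum_{j\geq0}\frac{(2\lambda)^j}{j!}(v\cdot w)^j.
\]
Since $\iint(v\cdot w)^j\,d\eta\,d\eta=\bigl|\int v^{\otimes j}\,d\eta\bigr|^2$, we have $\iint G_\lambda\,d\eta\,d\eta\geq0$. The function $v\mapsto\int G_\lambda(v,w)\,d\sigma_0(w)$ is constant and $\eta$ has total mass zero, so $\iint G_\lambda\,d\eta\,d\sigma_0=0$. It follows that
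\[
\iint(1-G_\lambda)\,d\sigma\,d\sigma\leq\iint(1-G_\lambda)\,d\sigma_0\,d\sigma_0.
\]
Integration against $dm(\lambda)$ gives the same inequality for the kernel $\psi(|v-w|^2)$.

Both measures have barycenter zero. Hence the double integral of $|v-w|^2=2-2v\cdot w$ equals $2(4\pi)^2$ for each of them, and we may replace $\psi$ by $g$. Finally, for every $v\in S^2$,
\[
\int g(|v-w|^2)\,d\sigma_0(w)=2\pi\int_{-1}^1g(2-2\tau)\,d\tau=\pi\int_0^4g(\beta)\,d\beta.\qedhere
\]
\end{proof}

\begin{proposition}[Admissibility of the visible star sets]\label{prop:admissible}
The function $\alpha=\rho^2$ satisfies \eqref{eq:constraint}.
\end{proposition}

\begin{proof}
For a chord from $x$ to $y$ in direction $u$, we have $a+b=(\nu(y)-\nu(x))\cdot u$. Therefore
\[
4ab\leq(a+b)^2\leq|\nu(x)-\nu(y)|^2\leq4.
\]
By Lemma~\ref{lem:convexity}, $0\leq g(4ab)\leq g(|\nu(x)-\nu(y)|^2)$. Using \eqref{eq:weight} and \eqref{eq:pairs}, we obtain
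\[
\int_\Ch W\rho^2\,d\mu
\leq\frac18\int_\Ch g(|\nu(x)-\nu(y)|^2)\,\frac{\rho^2}{ab}\,d\mu
\leq\frac18\int_{\partial E}\int_{\partial E}g(|\nu(x)-\nu(y)|^2)\,dy\,dx.
\]
The last integral depends only on the image $\sigma$ of the surface measure of $\partial E$ under $\nu$. This measure has mass $P(E)=4\pi$, and its barycenter vanishes by the divergence theorem. Lemma~\ref{lem:energy} now gives \eqref{eq:constraint}.
\end{proof}

\section{Proof of the three-dimensional inequalities}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Suppose first that $E$ is polyhedral and $R=1$. By \eqref{eq:radial}, \eqref{eq:gH}, and Propositions~\ref{prop:extremal} and~\ref{prop:admissible},
\[
P_k(E)\leq\int_\Ch H(\rho^2)\,d\mu+\frac c2\int_\Ch\rho^2\,d\mu
\leq\pi^2\int_0^4H\,d\beta+\frac c2\int_\Ch\rho^2\,d\mu.
\]
For the unit ball, $\rho^2=4a^2$. Lemma~\ref{lem:chords} then gives
\[
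2\int_B\int_B|z-z'|^{-2}\,dz\,dz'=\pi^2\int_0^4\beta\,d\beta=8\pi^2,\qquad
P_k(B)=\pi^2\int_0^4H\,d\beta+4\pi^2c.
\]
For the set $E$, inequalities \eqref{eq:second} and \eqref{eq:riesz} give $\int_\Ch\rho^2\,d\mu\leq8\pi^2r^4$. Consequently
\[
P_k(E)\leq P_k(B)-4\pi^2\psi'(4)(1-r^4).
\]

For general $R$, apply this inequality to $R^{-1}E$ and the kernel $k_R(\tau)=R^6k(R\tau)$. We have $P_{k_R}(R^{-1}E)=P_k(E)$, and $k_R$ satisfies \eqref{eq:kernel} with $\psi_R(\alpha)=R^2\psi(R^2\alpha)$. Since $\psi_R'(4)=R^4\psi'(4R^2)$, this proves \eqref{eq:general} for polyhedral sets.

The right-hand side of \eqref{eq:general} is continuous in $r,R>0$, because
\[
P_k(B_R)=8\pi^2R^2\int_0^1\Phi_k(2R\tau)\,\tau\,d\tau.
\]
Thus \eqref{eq:lsc} extends the inequality to all sets of finite perimeter. If $P_k(E)=P_k(B_R)$, then $\psi'>0$ forces $r=R$, and $E$ is a ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
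For $k(\tau)=\tau^{-3-s}$, the first equation in \eqref{eq:kernel} gives $\psi(\alpha)=\alpha^{(1-s)/2}/s$. This function has the required form, since
\[
\alpha^\gamma=\frac{\gamma}{\Gamma(1-\gamma)}\int_0^\infty(1-e^{-\lambda\alpha})\,\frac{d\lambda}{\lambda^{1+\gamma}}\qquad(0<\gamma<1).
\]
By \eqref{eq:ball3},
\[
4\pi^2R^4\psi'(4R^2)=\frac{2^{-s}\pi^2(1-s)}{s}R^{3-s}
=\frac{(1-s)^2(3-s)}{16}\,P_s(B_R).
\]
Hence \eqref{eq:general} is exactly \eqref{eq:main}. The equality statement follows from Theorem~\ref{thm:kernel} and \eqref{eq:ball3}.
\end{proof}

The passage from sets to functions is the level-set argument of Maz'ya \cite{MazyaBook}.

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Put $E_\tau=\{f>\tau\}$ for $\tau>0$ and $E_\tau=\{f\leq\tau\}$ for $\tau<0$. These sets have finite measure. With $D_\tau(x,y)=|\one_{E_\tau}(x)-\one_{E_\tau}(y)|$, we have
\[
|f(x)-f(y)|=\int_\R D_\tau(x,y)\,d\tau.
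\]
The norm of $D_\tau$ in $L^q(|x-y|^{-3-s}\,dx\,dy)$ is $(2P_s(E_\tau))^{1/q}$, and $q=(3-s)/2$. By Minkowski's integral inequality, Theorem~\ref{thm:main}, and the coarea formula, the left-hand side of \eqref{eq:sobolev} is at most
\[
\int_\R(2P_s(E_\tau))^{1/q}\,d\tau\leq(2C_s)^{1/q}\int_\R P(E_\tau)\,d\tau=(2C_s)^{1/q}|Df|(\R^3).
\]

Multiples of indicators of balls give equality at each step. Conversely, suppose that equality holds. Then almost every $E_\tau$ is null or a ball. Since $q>1$, equality in Minkowski's inequality makes almost all $D_\tau$ multiples of a single function. They take only the values $0$ and $1$, so the nonzero ones coincide, and so do the corresponding balls. The formula $f=\int_0^\infty\one_{E_\tau}\,d\tau-\int_{-\infty}^0\one_{E_\tau}\,d\tau$ shows that $f$ is a multiple of the indicator of that ball.
\end{proof}

\begin{remark}[Stability]
Let $\mathcal A(E)=\min_z|E\triangle(z+B_r)|/|E|$. Fusco, Maggi, and Pratelli \cite{FMP} proved that $R^2/r^2\geq1+c_0\mathcal A(E)^2$ with an absolute constant $c_0>0$. Since $\mathcal A(E)\leq2$, inequality \eqref{eq:main} gives an absolute constant $c_1>0$ such that
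\[
P_s(E)\leq\bigl(1-c_1(1-s)^2\mathcal A(E)^2\bigr)\,C_sP(E)^{(3-s)/2}.
\]
\end{remark}

\begin{example}[Nonpower kernels]
Condition \eqref{eq:kernel} is preserved by positive linear combinations, so it holds for sums of fractional kernels. It also holds for
\[
k(\tau)=\frac1{\tau^2(1+\tau)^2},\qquad \psi(\alpha)=\frac{\sqrt\alpha}{1+\sqrt\alpha}.
\]
Indeed, $\psi$ is a composition of Bernstein functions, it is bounded, and it vanishes at zero. Hence it has the representation in \eqref{eq:kernel}; see \cite[Chapter~3]{SSV}. This kernel is integrable on $\R^3$, so it is not a positive mixture of fractional kernels.
\end{example}

\begin{remark}[The role of the dimension]\label{rem:dimension}
In $\R^n$ the natural density is $\rho^{n-1}$. For $P_s$, the Euler equation then calls for the kernel $|\nu(x)-\nu(y)|^{4-n-s}$ in Proposition~\ref{prop:admissible}. This kernel is increasing and of negative type when $0<4-n-s<2$, that is, for $n=2$ and $n=3$. For $n\geq4$ it is decreasing, and the proof of that proposition fails.
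\end{remark}

\section{Rearrangement and two fractional perimeters}\label{sec:two}

From now on $n\geq2$ is arbitrary. The next lemma is an explicit form of the comparison of deficits in \cite{DNRV}. It rests on the truncated complement form of the Riesz inequality, as used in \cite{AL,FS,LH}.

\begin{lemma}\label{lem:deficits}
Let $0<s<t<1$. If $|E|=\omega_n$ and $P_t(E)<\infty$, then
\[
P_s(E)-P_s(B)\leq2^{t-s}\bigl(P_t(E)-P_t(B)\bigr).
\]
\end{lemma}

\begin{proof}
Let $k_+$ and $k_-$ be the positive and negative parts of
\[
2^{t-s}\tau^{-n-t}-\tau^{-n-s}=\tau^{-n-s}\bigl((2/\tau)^{t-s}-1\bigr).
\]
The kernel $k_-$ is integrable on $\R^n$ and vanishes for $\tau\leq2$. Since $B$ has diameter $2$,
\[
P_{k_-}(E)\leq\omega_n\int_{\R^n}k_-(|z|)\,dz=P_{k_-}(B).
\]
The kernel $k_+$ is nonincreasing and has bounded support. For $k_M=\min\{k_+,M\}$, inequality \eqref{eq:riesz} gives
\[
P_{k_M}(E)=\omega_n\int_{\R^n}k_M(|z|)\,dz-\int_E\int_Ek_M(|x-y|)\,dx\,dy\geq P_{k_M}(B).
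\]
By monotone convergence, $P_{k_+}(E)\geq P_{k_+}(B)$. The lemma follows from the identity $P_s+P_{k_+}=2^{t-s}P_t+P_{k_-}$, whose right-hand side is finite for both $E$ and $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
By scaling, assume that $|E|=\omega_n$. Put $\xi=P_t(E)/P_t(B)$ and $p=(n-s)/(n-t)>1$. By \cite{FS}, $\xi\geq1$, with equality only if $E$ is a ball. By \eqref{eq:ball}, the hypothesis $\theta_n(t)\leq\theta_n(s)$ says that $2^{t-s}P_t(B)\leq pP_s(B)$. Lemma~\ref{lem:deficits} therefore gives
\[
\frac{P_s(E)}{P_s(B)}\leq1+p(\xi-1)\leq\xi^p.
\]
This is \eqref{eq:two}. The last inequality is strict unless $\xi=1$, and balls give equality throughout.
\end{proof}

\section{Small orders in higher dimensions}\label{sec:small}

The bound in Lemma~\ref{lem:deficits} degenerates as $t\to1$. To reach the classical perimeter we need one more comparison of the type studied in \cite{DNRV}. We prove it by optimizing each visible star set separately, as in the Little Prince problem of \cite{KK}.

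We use the following theorem of Fusco and Julin \cite{FJ}. If $|E|=\omega_n$ and $\delta=P(E)-P(B)<\infty$, then, after a translation of $E$,
\begin{equation}\label{eq:FJ}
\int_{\partial^*E}\Bigl|\nu(x)-\frac{x}{|x|}\Bigr|^2\,dx\leq C\delta,
\end{equation}
where $\partial^*E$ is the reduced boundary. In this section, $C$ denotes constants that depend only on $n$.

\begin{lemma}\label{lem:half}
If $|E|=\omega_n$ and $P(E)<\infty$, then $P_{1/2}(E)-P_{1/2}(B)\leq C\delta$.
\end{lemma}

\begin{proof}
By \eqref{eq:lsc}, applied to approximating sets rescaled to volume $\omega_n$, we may assume that $E$ is polyhedral. Translate $E$ so that \eqref{eq:FJ} holds. The divergence theorem and $|E|=|B|$ give
\[
\frac12\int_{\partial E}\Bigl|\nu-\frac x{|x|}\Bigr|^2dx
=P(E)-(n-1)\int_E\frac{dx}{|x|}
=\delta+(n-1)\int_{E\triangle B}\Bigl|\frac1{|x|}-1\Bigr|\,dx.
\]
Let $d(x)=\min\{\bigl||x|-1\bigr|,1\}$. The last integrand is at least $d/2$, so
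\begin{equation}\label{eq:shell}
\int_{E\triangle B}d(x)\,dx\leq C\delta.
\end{equation}
If $U$ is bounded, Lipschitz, and radial, then subtracting its value on $\Sph$ gives
\begin{equation}\label{eq:test}
\Bigl|\int_EU\,dx-\int_BU\,dx\Bigr|\leq C\bigl(\|U\|_\infty+\|\nabla U\|_\infty\bigr)\delta.
\end{equation}

We first replace $P_{1/2}$ by a potential. Put $K(z)=|z|^{3/2-n}$ and $V_E=K*\one_E$. Then $V_E\in C^1(\R^n)$, and $0\leq V_E\leq C$ because $|E|=\omega_n$. By \eqref{eq:radial},
\[
P_{1/2}(E)\leq4\int_{\partial E}\int_{\{a>0\}}a\rho^{1/2}\,du\,dx.
\]
For fixed $a$, the function $\rho\mapsto4a\rho^{1/2}-\frac23\rho^{3/2}$ is largest at $\rho=2a$. Polar integration over the star set visible from $x$ gives $\frac23\int_{\{a>0\}}\rho^{3/2}\,du\leq V_E(x)$. Hence, with a constant $A_n$ depending only on $n$,
\begin{equation}\label{eq:prince}
P_{1/2}(E)\leq A_nP(E)+\int_{\partial E}V_E\,dx,
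\qquad\text{with equality for }E=B.
\end{equation}

Next we turn the boundary integral into a quadratic form. Fix $\chi\in C_c^\infty((0,\infty))$ with $0\leq\chi\leq1$ and $\chi(1)=1$, and let $X(x)=\chi(|x|)x/|x|$. Then $1-X\cdot\nu\geq0$, and \eqref{eq:test} gives
\[
\int_{\partial E}(1-X\cdot\nu)\,dx=\delta+\int_B\dv X\,dx-\int_E\dv X\,dx\leq C\delta.
\]
Since $V_E$ is bounded, it follows that
\begin{equation}\label{eq:quadratic}
\int_{\partial E}V_E\,dx\leq C\delta+\int_E\dv(V_EX)\,dx=C\delta+\int_E\int_E\kappa(x,z)\,dx\,dz,
\end{equation}
where, after symmetrization,
\[
\kappa(x,z)=\tfrac12K(x-z)\bigl(\dv X(x)+\dv X(z)\bigr)+\tfrac12\nabla K(x-z)\cdot\bigl(X(x)-X(z)\bigr).
\]
For the ball, $\int_{\partial B}V_B=\int_B\int_B\kappa$. The kernel $\kappa$ is symmetric and invariant under simultaneous rotations, and
\[
|\kappa(x,z)|\leq CK(x-z),\qquad
|\nabla_x\kappa(x,z)|\leq C\bigl(|x-z|^{1/2-n}+|x-z|^{3/2-n}\bigr).
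\]
Thus $U(x)=\int_B\kappa(x,z)\,dz$ is bounded, Lipschitz, and radial. With $f=\one_E-\one_B$, we have
\[
\int_E\int_E\kappa-\int_B\int_B\kappa=2\int Uf\,dx+\iint\kappa(x,z)f(x)f(z)\,dx\,dz.
\]
The first term on the right is at most $C\delta$ by \eqref{eq:test}. By symmetry, the second is at most
\[
C\int_{E\triangle B}\int_{\{z\in E\triangle B:\ d(z)\leq d(x)\}}K(x-z)\,dz\,dx.
\]
We claim that the inner integral is at most $Cd(x)$. If $d(x)\geq1/2$, this follows from $|E\triangle B|\leq2\omega_n$. If $d(x)<1/2$, the domain lies in the shell $\bigl||z|-1\bigr|\leq d(x)$. Since $n-3/2<n-1$, the integrals of $K(x-\cdot)$ over the spheres in this shell are bounded by $C$, and the claim follows.

By \eqref{eq:shell}, the second term is also at most $C\delta$. Hence \eqref{eq:quadratic} gives $\int_{\partial E}V_E\leq\int_{\partial B}V_B+C\delta$. Substituting this into \eqref{eq:prince} proves the lemma.
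\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Assume that $|E|=\omega_n$ and $s<1/2$. Lemma~\ref{lem:deficits} with $t=1/2$ and Lemma~\ref{lem:half} give
\[
P_s(E)-P_s(B)\leq C\bigl(P(E)-P(B)\bigr),
\]
where $C$ does not depend on $s$. By \eqref{eq:ball}, $P_s(B)\to\infty$ as $s\to0$. Choose $s_n\in(0,1/2)$ so that $CP(B)\leq P_s(B)$ for $0<s\leq s_n$. For these orders,
\[
\frac{P_s(E)}{P_s(B)}\leq\frac{P(E)}{P(B)}\leq\left(\frac{P(E)}{P(B)}\right)^{(n-s)/(n-1)}.
\]
The last inequality is strict unless $P(E)=P(B)$, that is, unless $E$ is a ball. Balls give equality throughout.
\end{proof}

\end{document}
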